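\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\hmu}{\hat{\mu}}
\newcommand{\eps}{\epsilon}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Closed Reeb orbits without index assumptions]{Multiplicity of closed Reeb orbits\\ without index assumptions}
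\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-degenerate contact form on the standard contact sphere $S^{2n+1}$ has at least $\min\{n+1,4\}$ simple closed Reeb orbits, with no assumption on indices or actions. This settles the non-degenerate multiplicity conjecture for $S^5$ and $S^7$, and raises the unconditional lower bound from two to four in all higher dimensions. The proof rests on a rigidity theorem: when there are finitely many simple orbits, the number of good orbits of index $j>n$ depends only on the parity of $j$. We also obtain the sharp bound in every dimension, for the sphere and for other prequantization bundles, under conditions on the orbits of one parity only.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A contact form on a prequantization bundle $M^{2n+1}\to B$ is expected to have at least $r_B=\dim H_*(B;\Q)$ simple closed Reeb orbits. For the standard sphere, where $B=\CP^n$, this is the multiplicity conjecture: the boundary of a star-shaped domain in $\R^{2n+2}$ should carry at least $n+1$ such orbits. The conjecture holds for $n=1$, \cite{CGH}, and for dynamically convex forms in all dimensions, \cite{CGG1}; see \cite{LZ} for the non-degenerate convex case. Here we study non-degenerate forms, with the aim of removing all hypotheses on the index.

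Our starting point is the theorem of Ginzburg, G\"urel and Macarini, \cite[Thm.\ 2.1]{GGM}, which extends a result of Duan, Liu, Long and Wang for the sphere, \cite{DLLW1}. It gives the bound $r_B$ for a large class of bundles under two conditions on the contractible orbits. First, the mean indices must be all positive or all negative. Second, no good orbit may have index $0$ if $n$ is odd, or index $0$ or $\pm1$ if $n$ is even. The existence of three orbits on $S^5$ without such conditions is singled out in \cite{GGM} as an open problem.

Both conditions have since been weakened. Non-vanishing of the mean indices suffices in place of the first, \cite{DLLW2}, and on the sphere an orbit of negative mean index forces infinitely many simple orbits, \cite{CGG2}. Abreu and Macarini allow the excluded indices to be $\pm j$ for other values of $j$, \cite{AM}. Liu and Xie obtain partial bounds for even $n$ when only the index $0$ is excluded, \cite{Li,Xi}. On $S^5$ there are three orbits provided that no simple orbit has index zero, \cite{DLLQW}. Most recently, Fan and Zhao proved the bound $n+1$ on the sphere when all mean indices are positive and those of the orbits with $\mu\not\equiv n\pmod 2$ are at least one, \cite{FZ}. Each of these results retains an index hypothesis. Without one, the best bound known to us for non-degenerate forms on $S^{2n+1}$, $n\geq 2$, is two, which goes back to Hu and Long, \cite{HL}.

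We prove the unconditional bound $\min\{n+1,4\}$; see Theorem \ref{thm:main}. It is sharp on $S^5$ and $S^7$, and in particular answers the question from \cite{GGM}. For $n\geq4$ we do not prove the full conjecture, and Remark \ref{rmk:limit} explains where the argument stops. In all dimensions we obtain the sharp bound under an index condition much weaker than that of \cite{GGM} (Theorem \ref{thm:gap}), and we extend the criterion of Fan and Zhao to prequantization bundles (Theorem \ref{thm:preq}).

The main step is Theorem \ref{thm:rigid}: for a flow on the sphere with finitely many simple orbits, the number of good orbits of a given large index depends only on its parity. This does not follow from Morse inequalities. We use filtered symplectic homology with coefficients in $\F_p$, and the idea of playing the Smith inequality against the bound on the length of bars, which is due to \c{C}ineli, Ginzburg and G\"urel, \cite{CGG1,CGG2}. It produces long action intervals on which the homology has constant dimension. We show that on suitable such intervals every good orbit raises the degree of one homology class by two, and this determines the number of orbits of each index. An arithmetic argument then shows that a single orbit can produce such a regular pattern only if its index grows exactly linearly.

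The results are stated in Section \ref{sec:results}, and the background is collected in Section \ref{sec:prelim}. Section \ref{sec:IR} contains the combinatorial part of the argument. The theorems are proved in Section \ref{sec:proofs}.

\section{Main results}
\label{sec:results}

A contact form is \emph{non-degenerate} if all its closed Reeb orbits, iterated ones included, are non-degenerate. We write $\mu(\gamma)$ and $\hmu(\gamma)$ for the Conley--Zehnder index and the mean index of a contractible closed orbit $\gamma$. An orbit is \emph{good} if its index has the same parity as that of the underlying simple orbit, and \emph{bad} otherwise. Let $c_j$ be the number of good contractible closed orbits of index $j$, simple or not. Congruences between indices are always modulo $2$.

\subsection{Multiplicity results for the sphere}

\begin{theorem}
\label{thm:main}
Every non-degenerate contact form supporting the standard contact structure on $S^{2n+1}$ has at least $\min\{n+1,4\}$ simple closed Reeb orbits. More precisely, if such a form has at most $n$ simple closed orbits, then at least two of them have even index and at least two have odd index.
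\end{theorem}

\begin{corollary}
The boundary of a star-shaped domain with non-degenerate Reeb flow carries at least three simple closed orbits in $\R^6$ and at least four in $\R^8$.
\end{corollary}

Irrational ellipsoids show that both numbers are optimal. In higher dimensions we also have the following criterion.

\begin{theorem}
\label{thm:gap}
Let $\alpha$ be a non-degenerate contact form on the standard sphere $S^{2n+1}$. If $c_j+c_{-j}\leq 2$ for some integer $j\not\equiv n$, then $\alpha$ has at least $n+1$ simple closed Reeb orbits.
\end{theorem}

The hypotheses of \cite[Thm.\ 2.1]{GGM} give $c_j+c_{-j}=0$ for $j=0$ or $j=1$, so Theorem \ref{thm:gap} contains that result for the sphere. It requires nothing of the mean indices. Both theorems are derived from the next one.

\begin{theorem}
\label{thm:rigid}
Let $\alpha$ be a non-degenerate contact form on the standard sphere $S^{2n+1}$ with finitely many simple closed Reeb orbits. Then every closed orbit has positive mean index, and there is an integer $D\geq0$ such that, for all $j>n$,
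\[
c_j=\begin{cases} D+1&\text{if } j\equiv n,\\ D&\text{if } j\not\equiv n.\end{cases}
\]
\end{theorem}

Negative mean indices were already excluded in \cite[Thm.\ B]{CGG2}. For an irrational ellipsoid $D=0$.

\subsection{Prequantization bundles}
\label{sec:preq}

Let $(M^{2n+1},\xi)$ be a prequantization bundle over a closed symplectic manifold $(B,\omega)$. Assume that $\omega|_{\pi_2(B)}\neq0$, that $c_1(TB)$ is a positive multiple of $[\omega]$ on $\pi_2(B)$, and that $H_i(B;\Q)=0$ for odd $i$. Denote by $c_B$ the minimal Chern number of $B$. Let $\alpha$ be a non-degenerate contact form supporting $\xi$. To have equivariant symplectic homology available, we impose one of the following conditions.
\begin{itemize}
\item[(F)] $M$ has a strong filling $(W,\Omega)$ such that $\Omega$ and $c_1(TW)$ vanish on $\pi_2(W)$ and $\pi_1(M)\to\pi_1(W)$ is injective.
\item[(NF)] $c_1(\xi)=0$ in $H^2(M;\Z)$, $c_B\geq2$, and every contractible closed orbit of $\alpha$ has index greater than $3-n$.
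\end{itemize}

\begin{theorem}
\label{thm:preq}
In this setting, assume that $|\hmu(\gamma)|\geq1$ for every good contractible closed orbit $\gamma$ with $\mu(\gamma)\not\equiv n$. Then $\alpha$ has at least $r_B=\dim H_*(B;\Q)$ geometrically distinct contractible closed Reeb orbits.
\end{theorem}

No index value is excluded here, the mean indices may have either sign, and the condition $c_B>n/2$ of \cite{GGM} is absent. The theorem applies to the unit cosphere bundles of compact rank one symmetric spaces of dimension greater than two, where it is sharp by the Katok--Ziller examples; see \cite[Sect.\ 2.1]{GGM}. For the sphere it is essentially due to Fan and Zhao, \cite{FZ}, whose proof is different. In general its index hypothesis is not comparable with that of \cite{GGM}.

\begin{remark}
\label{rmk:limit}
Let $\theta_1,\theta_2>0$ be irrational with $1/\theta_1+1/\theta_2=N\in\N$. Then $\lfloor u/\theta_1\rfloor+\lfloor u/\theta_2\rfloor=uN-1$ for every rational $u>0$ with $uN\in\Z$. Hence the two sequences $2\lfloor k\theta_i\rfloor+1$ together take each odd value $j\geq3$ exactly $N$ times. If $N$ is even, the two sequences
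\[
2\lfloor k\theta_i+1/2\rfloor=\big(2\lfloor 2k\theta_i\rfloor+1\big)+\big(2\lfloor -k\theta_i\rfloor+1\big)
\]
together take each even value $j\geq 2$ exactly $N$ times. All these sequences have the form \eqref{eq:iter} of an index sequence. Take one pair of each kind, with suitable large consecutive values of $N$. For any $n\geq2$ this gives four sequences satisfying the conclusions of Theorem \ref{thm:rigid} and Proposition \ref{prop:res}. We do not expect them to come from a Reeb flow on the sphere, but our arguments do not rule this out.
\end{remark}

\section{Preliminaries}
\label{sec:prelim}

\subsection{The Conley--Zehnder index under iteration}

Let $\alpha$ be a non-degenerate contact form on $(M^{2n+1},\xi)$, where $c_1(\xi)|_{\pi_2(M)}=0$. Indices of contractible orbits are computed using capping disks. Call a good contractible orbit \emph{primitive} if it is not an iterate of a shorter contractible orbit. Every good contractible orbit is an iterate of a unique primitive one, and distinct primitive orbits have distinct images. On the sphere, primitive means simple.

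Put $\psi(s)=1-2(s-\lfloor s\rfloor)$. This function is $1$-periodic, has zero mean, and is odd on $\R\setminus\Z$. By the iteration formula, \cite[Chaps.\ 8, 9]{Lo}, for a primitive orbit $y$ there are an integer $h$ and irrational numbers $\theta_1,\dots,\theta_e$, with $0\leq e\leq n$, such that
\begin{equation}
\label{eq:iter}
\mu(y^k)=kh+\sum_{q=1}^e\big(2\lfloor k\theta_q\rfloor+1\big)=k\hmu(y)+\sum_{q=1}^e\psi(k\theta_q)
\end{equation}
for all $k\in\N$. In particular,
\begin{equation}
\label{eq:range}
|\mu(y^k)-k\hmu(y)|\leq n.
\end{equation}
If $h$ is even, all iterates of $y$ are good, and we set $w(y)=1$. If $h$ is odd, exactly the odd iterates are good; then we call $y$ \emph{alternating} and set $w(y)=1/2$. The \emph{parity} of $y$ is that of $\mu(y)$, and it is shared by all good iterates of $y$.

For a finite set $X$ of primitive orbits with non-zero mean indices, let $c_j(X)$ be the number of their good iterates of index $j$. Let $a(X)$ be the number of non-alternating orbits in $X$, and put
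\[
\sigma(X)=\sum_{y\in X}\frac{w(y)}{|\hmu(y)|}.
\]
By \eqref{eq:range},
\begin{equation}
\label{eq:density}
\sum_{|j|\leq N}c_j(X)=\sigma(X)N+O(1).
\end{equation}
We split the set $\PP$ of all primitive orbits into $\PP_+$, consisting of the orbits with $\mu\equiv n$, and its complement $\PP_-$. We write $r=\#\PP$, $r_\pm=\#\PP_\pm$, $a_\pm=a(\PP_\pm)$ and $\sigma_\pm=\sigma(\PP_\pm)$.

\subsection{Equivariant symplectic homology of prequantizations}

In the setting of Section \ref{sec:preq}, the contractible part $\HC^0_*(M)$ of the positive equivariant symplectic homology over $\Q$ is the homology of a complex freely generated by the good contractible orbits and graded by $\mu$; see \cite[Prop.\ 3.3]{GG} and \cite[Sect.\ 3.3]{GGM}. By \cite[Prop.\ 3.1]{GGM},
\begin{equation}
\label{eq:HC}
\HC^0_j(M)\cong\bigoplus_{k\geq1}H_{j-2kc_B+n}(B;\Q).
\end{equation}
The sphere satisfies (F), with $r_B=c_B=n+1$.

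\subsection{Filtered symplectic homology}
\label{sec:SH}

A contact form $\alpha$ on the standard sphere is the restriction of the Liouville form to the boundary of a star-shaped domain $W\subset\R^{2n+2}$. Assume that $\alpha$ is non-degenerate and has finitely many simple closed orbits. Denote the action of an orbit $\gamma$ by $\CA(\gamma)$ and the action spectrum by $\CS$.

Fix an odd prime $p$. For $t>0$ outside $\CS$, let $V^t=\SH^t(W;\F_p)$ be the non-equivariant filtered symplectic homology, that is, the Floer homology of a Hamiltonian of slope $t$. These are finite-dimensional graded spaces with natural maps $V^s\to V^t$ for $s\leq t$. We use the following standard properties, with the conventions of \cite[Sect.\ 2]{CGG1}.

\smallskip\noindent
(S1) \emph{Exact sequence.} The map $V^s\to V^t$ is an isomorphism if $[s,t]\cap\CS=\emptyset$. If $s<a<t$ and $[s,t]\cap\CS=\{a\}$, there is a long exact sequence
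\[
\cdots\to V^s_j\to V^t_j\to\bigoplus_{\CA(\gamma)=a}\SH_j(\gamma)\xrightarrow{\ \delta\ }V^s_{j-1}\to\cdots.
\]
As $p$ is odd, the local homology $\SH(\gamma)$ vanishes for bad $\gamma$. For good $\gamma$ it has a basis $\check\gamma,\hat\gamma$ in degrees $\mu(\gamma)$ and $\mu(\gamma)+1$.

\smallskip\noindent
(S2) \emph{BV operator.} All terms of this sequence carry an operator $\Delta$ of degree $+1$ commuting with the maps up to sign. If a good orbit $\gamma$ is the $k$-fold cover of a simple orbit, then $\Delta\check\gamma=\pm k\hat\gamma$. See \cite{BO}, \cite[Sect.\ 3]{Gu} and \cite[Sect.\ 5]{Zh}.

\smallskip\noindent
(S3) \emph{Bounded bars.} There is a constant $C$, independent of $p$, such that $V^s\to V^t$ is zero whenever $t-s>C$; see \cite{GS} and \cite[Sect.\ 2]{CGG1}. For the independence of $p$, recall that this map is multiplication by the unit. Over any field, the unit vanishes in the filtered homology of $W$ above the capacity of a ball containing $W$, because it does so for the ball.

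\smallskip\noindent
(S4) \emph{Smith inequality.} For any star-shaped domain $W'$, degenerate or not, and $pt$ outside its spectrum,
\[
\dim\SH^{pt}(W';\F_p)\geq\dim\SH^t(W';\F_p).
\]
This is due to Shelukhin and Zhao, \cite{SZ}, following Seidel, \cite{Se}. For this formulation see \cite[Sect.\ 2]{CGG1}.

\smallskip\noindent
(S5) \emph{Stability;} cf.\ \cite{CFHW}. Let $f$ be a smooth function equal to $1$ near a simple orbit $x$ and to $0$ near the other simple orbits. Let $W_\eps$ be the domain corresponding to $(1-\eps f)\alpha$. In any fixed bounded action range, and for small $\eps>0$, the closed orbits of this form are those of $\alpha$. The actions of the iterates of $x$ are multiplied by $1-\eps$, and the other actions are unchanged.

Continuation identifies $\SH^t(W_\eps;\F_p)$ with $V^t$, for $t$ in a fixed compact set disjoint from $\CS$ and small $\eps$. It also identifies the exact sequences of the action window $(s,t)$ from (S1). This identification respects the splitting into local homology, since the trajectories involved have energy $O(\eps)$ and thus stay near a single orbit. Consequently, if $\gamma$ is an iterate of $x$ with action $a$, and $(1-\eps)a<a'<a$, there is an exact sequence
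\begin{equation}
\label{eq:partial}
\cdots\to V^s_j\to\SH^{a'}_j(W_\eps;\F_p)\to\SH_j(\gamma)\xrightarrow{\ \delta\ }V^s_{j-1}\to\cdots
\end{equation}
whose connecting map is the restriction of the one in (S1).

\section{Index recurrence}
\label{sec:IR}

This section uses only the formula \eqref{eq:iter}. We write $\|\cdot\|$ for the distance to the nearest integer.

\subsection{Recurrence with bounded gaps}

The first lemma is a counting version of the common index jump and index recurrence theorems of \cite{LZ} and \cite[Thm.\ 4.1]{GGM}; cf.\ \cite[Sect.\ 4]{FZ}. We need the recurrence to occur with bounded gaps, so we give the proof.

\begin{lemma}
\label{lem:rec}
Let $X$ be a finite set of primitive orbits with positive mean indices, and let $j_0\in\N$. There is an infinite set of positive even integers $d$, with bounded gaps, such that for all $|j|\leq j_0$,
\[
c_{d+j}(X)=c_j(X)+c_{-j}(X)+z_{d,j}.
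\]
Here $0\leq z_{d,j}\leq a(X)$, and $z_{d,j}=0$ when $|j|>n$.
\end{lemma}

\begin{proof}
Choose $\ell_0$ with $\ell_0\hmu(y)>j_0+n+1$ for all $y\in X$. Choose $0<\eps<1/(2n+1)$ smaller than all the numbers $\|\ell\theta_q(y)\|$ with $1\leq\ell\leq\ell_0$ and $y\in X$.

For $N\in\N$, put $d=2N$ and let $k_y$ be twice the integer nearest to $N/\hmu(y)$. If all the numbers $N/\hmu(y)$ and $2N\theta_q(y)/\hmu(y)$ are sufficiently close to integers, then
\[
|k_y\hmu(y)-d|<\eps\quad\text{and}\quad\|k_y\theta_q(y)\|<\eps
\]
for all $y$ and $q$. Such $N$ are the return times of a translation of a torus to a neighborhood of zero, so they have bounded gaps. We keep only those for which all $k_y>\ell_0$.

Set $\mu(y^{-\ell})=-\mu(y^\ell)$, so that \eqref{eq:iter} holds for negative exponents too. For $1\leq|\ell|\leq\ell_0$, the choice of $\eps$ gives $|\psi((k_y+\ell)\theta_q)-\psi(\ell\theta_q)|<2\eps$. Hence the integers $\mu(y^{k_y+\ell})$ and $d+\mu(y^\ell)$ differ by less than $(2n+1)\eps<1$, and so they are equal. For $|\ell|>\ell_0$, both $|\mu(y^{k_y+\ell})-d|$ and $|\mu(y^\ell)|$ exceed $j_0$, by \eqref{eq:range}.

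Since $k_y$ is even, $y^{k_y+\ell}$ is good exactly when $y^{|\ell|}$ is. Thus the iterates with $\ell>0$ contribute $c_j(X)$ to $c_{d+j}(X)$, and those with $\ell<0$ contribute $c_{-j}(X)$. The remaining iterate $y^{k_y}$ is good only for non-alternating $y$, and its index lies in $[d-n,d+n]$.
\end{proof}

\begin{corollary}
\label{cor:const}
Let $X$ be as in Lemma \ref{lem:rec}, with all orbits of the same parity, and consider only integers $j$ of this parity. Assume that for every $L$ there are intervals of length $L$, arbitrarily far to the right, on each of which $c_j(X)$ is constant. Then $c_j(X)=2\sigma(X)$ for all $j>n$.
\end{corollary}

\begin{proof}
Let $j,j'>n$. By \eqref{eq:range}, $c_{-j}(X)=c_{-j'}(X)=0$. By Lemma \ref{lem:rec}, $c_{d+j}(X)=c_j(X)$ and $c_{d+j'}(X)=c_{j'}(X)$ for a set of even $d$ with bounded gaps. For some such $d$, both $d+j$ and $d+j'$ lie in one of the given intervals. Hence $c_j(X)=c_{j'}(X)$, and \eqref{eq:density} determines the common value.
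\end{proof}

\subsection{The case of a single orbit}

\begin{lemma}
\label{lem:single}
Let $y$ be a primitive orbit with $\hmu(y)>0$. Assume that $c_j(\{y\})=N$ for all $j>n$ with $j\equiv\mu(y)$. Then $\mu(y^k)=k\hmu(y)$ for all good iterates $y^k$, and $N=1$.
\end{lemma}

\begin{proof}
Write $\hmu=\hmu(y)$. By \eqref{eq:density}, $N=2w(y)/\hmu$, so $N\geq1$ and $\hmu$ is rational. It suffices to prove the first assertion, for it shows that distinct good iterates have distinct indices. We may assume that $e\geq1$ in \eqref{eq:iter}.

We regard the index as a function on a torus and show that it cannot jump. Let $\theta=(\theta_1,\dots,\theta_e)\in\R^e/\Z^e$. Choose an even $K\in\N$ such that $K\hmu\in2\Z$ and the closure $T$ of $\{lK\theta\mid l\in\Z\}$ is connected. Then $T$ is a torus, and the points $lK\theta$ with $l\geq l_0$ are dense in it for every $l_0$. Each coordinate $z_q$ is a non-trivial character of $T$, because $\theta_q$ is irrational. For $k\in\Z$, define
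\[
Z_k=\bigcup_q\{z\in T\mid z_q+k\theta_q=0\},\qquad
m_k(z)=k\hmu+\sum_q\psi(z_q+k\theta_q)\quad\text{for } z\in T\setminus Z_k.
\]
The set $Z_k$ is a finite union of cosets of codimension-one subtori, which we call \emph{walls}. The function $m_k$ is continuous, and for large $l$,
\begin{equation}
\label{eq:mk}
m_k(lK\theta)=\mu(y^{k+lK})-lK\hmu\in\Z.
\end{equation}
Hence $m_k$ is integer-valued and locally constant on $T\setminus Z_k$.

\smallskip\noindent\emph{Step 1: for $k\neq k'$, the sets $Z_k$ and $Z_{k'}$ have no wall in common.}
Suppose that $z_q=-k\theta_q$ and $z_{q'}=-k'\theta_{q'}$ on the same wall. Then the characters $z_q$ and $z_{q'}$ vanish on the same codimension-one subtorus. Therefore $uz_q=vz_{q'}$ on $T$ for some non-zero integers $u,v$. Evaluating at $K\theta$ and on the wall, we get
\[
K(u\theta_q-v\theta_{q'})\in\Z\quad\text{and}\quad ku\theta_q-k'v\theta_{q'}\in\Z.
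\]
It follows that $K(k-k')v\theta_{q'}\in\Z$, and so $k=k'$.

\smallskip\noindent\emph{Step 2: if $y^{k_1}$ is good, then $m_{k_1}$ is constant.}
Let $\CK$ be the finite set of integers $k$ with $|k-k_1|\hmu\leq2n$, where $k$ is required to be odd if $y$ is alternating. Let $J$ be the set of integers $j\equiv\mu(y)$ with $|j-k_1\hmu|\leq n$. By \eqref{eq:mk}, all values of $m_{k_1}$ lie in $J$. We claim that
\begin{equation}
\label{eq:count}
\#\{k\in\CK\mid m_k(z)=j\}=N\quad\text{for all } j\in J\text{ and } z\notin\bigcup_{k\in\CK}Z_k.
\end{equation}
For $z=lK\theta$ with $l$ large, the left-hand side is the number of good iterates of $y$ of index $j+lK\hmu$, by \eqref{eq:range} and \eqref{eq:mk}. This number is $N$. The general case follows by density.

Let $\Sigma$ be the union of the sets $Z_{k_1}\cap Z_k$ over $k\in\CK\setminus\{k_1\}$. Take a point of $Z_{k_1}\setminus\Sigma$. On a small neighborhood $U$ of it, all $m_k$ with $k\in\CK\setminus\{k_1\}$ are defined and constant. By \eqref{eq:count}, $m_{k_1}$ is then constant on $U\setminus Z_{k_1}$. Thus $m_{k_1}$ extends to a locally constant function on $T\setminus\Sigma$. By Step 1, $\Sigma$ is a finite union of closed submanifolds of codimension at least two, and it is empty if $\dim T=1$. Hence $T\setminus\Sigma$ is connected, and $m_{k_1}$ is constant.

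\smallskip
Finally, each function $\psi(z_q+k_1\theta_q)$ has zero mean over $T$. So the constant is $k_1\hmu$, and $\mu(y^{k_1})=m_{k_1}(0)=k_1\hmu$.
\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:preq}}

We average the Morse inequalities against a tent function. The leading term gives the usual resonance relation; cf.\ \cite[Sect.\ 3.5]{GGM}. The constant term counts orbits. For the sphere and positive mean indices, the resulting lower bound on $a_+-a_-$ also follows from \cite[Sect.\ 4]{FZ}.

\begin{proposition}
\label{prop:res}
In the setting of Section \ref{sec:preq}, assume that $\PP$ is finite and that all orbits in $\PP_-$ have non-zero mean index. Then so do all orbits in $\PP_+$, and
\[
\sigma_+-\sigma_-=\frac{r_B}{2c_B},\qquad |a_+-a_--r_B|\leq2\sigma_-.
\]
\end{proposition}

\begin{proof}
Let $b_j=\dim\HC^0_j(M)$, and let $\rho_j$ be the rank of the differential from degree $j$ to degree $j-1$. Then
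\begin{equation}
\label{eq:morse}
c_j=b_j+\rho_j+\rho_{j+1}.
\end{equation}
By hypothesis $c_j$ is finite for $j\not\equiv n$. Hence all $\rho_j$ are finite, and so are all $c_j$. By \eqref{eq:range}, no primitive orbit has zero mean index.

For $N\in\N$, put $\phi(s)=\max\{0,1-|s|/N\}$ and
\[
E_N=\sum_j(-1)^{j-n}\phi(j)(c_j-b_j)=\sum_j(-1)^{j-n}\rho_j\big(\phi(j)-\phi(j-1)\big).
\]
One of the integers $j$ and $j-1$ is not congruent to $n$. Therefore, by \eqref{eq:morse} and \eqref{eq:density},
\begin{equation}
\label{eq:EN}
|E_N|\leq\frac1N\sum_{-N<j\leq N}\rho_j\leq\frac1N\sum_{|j|\leq N}c_j(\PP_-)=\sigma_-+o(1).
\end{equation}

We now compute $E_N$ as $N\to\infty$. Summing an arithmetic progression gives, for fixed $u>0$ and $s\in\R$,
\begin{equation}
\label{eq:tent}
\sum_{k\geq1}\phi(ku+s)=\frac N{2u}-\frac12-\frac su+O(1/N).
\end{equation}
By \eqref{eq:HC}, $b_j=0$ unless $j\equiv n$. Using \eqref{eq:tent} and Poincar\'e duality, we get
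\[
\sum_j\phi(j)b_j=\sum_i\dim H_i(B;\Q)\Big(\frac N{4c_B}-\frac12-\frac{i-n}{2c_B}\Big)+o(1)=\frac{r_BN}{4c_B}-\frac{r_B}2+o(1).
\]

Next fix $y\in\PP$ and write $\hmu=\hmu(y)$. If $n<k|\hmu|<N-n$, then by \eqref{eq:iter},
\[
\phi\big(\mu(y^k)\big)-\phi(k\hmu)=-\frac{\operatorname{sign}\hmu}{N}\sum_q\psi(k\theta_q).
\]
If $k|\hmu|\geq N+n$, both terms on the left vanish. For the remaining $O(1)$ values of $k$, their difference is $O(1/N)$. Each sequence $k\theta_q$ is equidistributed modulo one, both for all $k$ and for odd $k$, and $\psi$ has zero mean. So the sum of these differences over the good iterates is $o(1)$. Apply \eqref{eq:tent} with $(u,s)=(|\hmu|,0)$ if $y$ is non-alternating, and with $(u,s)=(2|\hmu|,-|\hmu|)$ if it is alternating. This gives
\[
\sum_{y^k\text{ good}}\phi\big(\mu(y^k)\big)=\frac{w(y)N}{2|\hmu|}+o(1)-\begin{cases}1/2&\text{if $y$ is non-alternating,}\\0&\text{if $y$ is alternating.}\end{cases}
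\]
Altogether,
\[
E_N=\frac N2\Big(\sigma_+-\sigma_--\frac{r_B}{2c_B}\Big)-\frac12(a_+-a_--r_B)+o(1).
\]
Comparison with \eqref{eq:EN} proves both assertions.
\end{proof}

To prove Theorem \ref{thm:preq}, we may assume that $\PP$ is finite. Note that $a_-+r_-=\sum_{y\in\PP_-}2w(y)$. By Proposition \ref{prop:res},
\[
r\geq a_++r_-\geq r_B+a_-+r_--2\sigma_-=r_B+\sum_{y\in\PP_-}2w(y)\Big(1-\frac1{|\hmu(y)|}\Big)\geq r_B. \tag*{\qed}
\]

\subsection{Proof of Theorem \ref{thm:rigid}}

We keep the notation of Section \ref{sec:SH}. Let $P^t(\zeta)=\sum_j\dim V^t_j\,\zeta^j$ be the Poincar\'e polynomial of $V^t$; it depends on $p$.

For $t>C$, filter $V^t$ by the images of the spaces $V^s$. By (S3), these images vanish for $s<t-C$. By (S1), the successive quotients are subquotients of sums of local homology groups. Hence
\begin{equation}
\label{eq:window}
\dim V^t_j\leq\#\big\{\gamma\text{ good}\mid t-C\leq\CA(\gamma)\leq t,\ \mu(\gamma)\in\{j-1,j\}\big\}.
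\end{equation}
In particular, for all $t>C$ and all $p$,
\[
\dim V^t\leq D_0:=2\sum_{x\in\PP}\big(C/\CA(x)+1\big);
\]
cf.\ \cite[Thm.\ C]{CGG2}.

\begin{lemma}
\label{lem:long}
There is $\eta>0$ with the following property. For every odd prime $p$ there are open intervals $J$ of length $p\eta$, arbitrarily far to the right, such that $(J/p)\cap\CS=\emptyset$ and $\dim V^t=\dim V^{t/p}$ for all $t\in J\setminus\CS$.
\end{lemma}

\begin{proof}
The number of points of $\CS$ in an interval of unit length is uniformly bounded. So there is $\eta>0$ such that each interval of unit length contains an open interval of length $\eta$ disjoint from $\CS$.

Fix $p$. The function $\dim V^t$ is bounded and locally constant off $\CS$, so it takes its maximal value $d_p$ on some open interval $I$. If $t\notin\CS$, then $t/p\notin\CS$. Hence (S4) and maximality give $\dim V^t=d_p$ for all $t\in p^kI\setminus\CS$ and all $k\geq0$. For every large $k$, the interval $p^kI$ contains an open interval $I'$ of length $\eta$ disjoint from $\CS$. Take $J=pI'$.
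\end{proof}

\begin{lemma}
\label{lem:step}
Let $J$ be as in Lemma \ref{lem:long}. For $s<t$ in $J\setminus\CS$,
\begin{equation}
\label{eq:step}
P^t(\zeta)-P^s(\zeta)=(\zeta-\zeta^{-1})\sum_{\substack{\gamma\text{ good}\\ s<\CA(\gamma)<t}}\zeta^{\mu(\gamma)}.
\end{equation}
\end{lemma}

\begin{proof}
It suffices to treat the case where $[s,t]\cap\CS$ is a single point $a$. Since $J/p$ misses $\CS$, we have $\dim V^s=\dim V^{a/p}=\dim V^t$. Let $l$ be the number of good orbits of action $a$. By (S1), $\dim V^t=\dim V^s+2l-2\rk\delta$. Hence $\rk\delta=l$.

Let $\gamma$ be one of these $l$ orbits. We claim that the restriction of $\delta$ to $\SH(\gamma)$ has rank at most one. Apply (S5) to the simple orbit underlying $\gamma$, with $\eps$ small. Since $a/p\notin\CS$, we have $\SH^{a'/p}(W_\eps;\F_p)\cong V^{a/p}$. Then \eqref{eq:partial} and the Smith inequality for $W_\eps$ give
\[
\dim V^s+2-2\rk\delta|_{\SH(\gamma)}=\dim\SH^{a'}(W_\eps;\F_p)\geq\dim V^{a/p}=\dim V^s,
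\]
which proves the claim.

The multiplicity $k$ of $\gamma$ is prime to $p$, again because $a/p\notin\CS$. By (S2),
\[
\delta\hat\gamma=\pm k^{-1}\Delta\delta\check\gamma.
\]
If $\delta\hat\gamma$ were non-zero, $\delta\check\gamma$ would be non-zero too. These two classes have different degrees, so this would contradict the claim. Thus $\delta\hat\gamma=0$ for every $\gamma$.

Since $\rk\delta=l$, the $l$ classes $\delta\check\gamma$ are linearly independent. So the kernel of $V^s\to V^t$ has one basis vector of degree $\mu(\gamma)-1$ for each $\gamma$, and the cokernel has one of degree $\mu(\gamma)+1$. This is \eqref{eq:step}.
\end{proof}

We now read off the number of orbits of each index. For a simple orbit $x$, put $\lambda(x)=\hmu(x)/\CA(x)$. Divide $\PP$ into \emph{classes}, two orbits being in the same class when they have the same parity and the same value of $\lambda$. Let $\Lambda=\max|\lambda(x)|$ and $C_1=\Lambda C+n+1$. By \eqref{eq:range} and \eqref{eq:window}, for $t>C$ every exponent of $P^t$ lies within $C_1$ of $\lambda(x)t$ for some $x\in\PP$.

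Fix $L>0$ and choose an odd prime $p$ with $p\eta>L$. By Lemmas \ref{lem:long} and \ref{lem:step}, the identity \eqref{eq:step} holds with $t=s+L$ for arbitrarily large $s$. Every exponent occurring in it lies in one of the intervals
\[
I_\lambda=[\lambda s-\Lambda L-C_1,\ \lambda s+\Lambda L+C_1],
\]
where $\lambda$ runs over the finitely many values $\lambda(x)$. When $s$ is large, these intervals are pairwise disjoint.

Let $X$ be a class with ratio $\lambda$. Keep only those terms of \eqref{eq:step} whose exponents lie in $I_\lambda$ and have parity opposite to that of $X$. We obtain
\begin{equation}
\label{eq:class}
Q^t(\zeta)-Q^s(\zeta)=(\zeta-\zeta^{-1})\sum_j c'_j\zeta^j.
\end{equation}
Here $c'_j$ counts the good iterates of orbits in $X$ with index $j$ and action in $(s,t)$. The Laurent polynomials $Q^s$ and $Q^t$ have non-negative coefficients, and their exponents lie within $C_1$ of $\lambda s$ and $\lambda t$, respectively. Setting $\zeta=1$ shows that $Q^s(1)=Q^t(1)=:N$, and $N\leq D_0$.

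\smallskip\noindent\emph{Positivity.}
Differentiate \eqref{eq:class} at $\zeta=1$. For any $x\in X$ we get
\[
\frac L{\CA(x)}-2\leq2\sum_jc'_j\leq N(\lambda L+2C_1).
\]
If $\lambda\leq0$, the right-hand side is at most $2C_1D_0$. This bound is independent of $L$ and $p$, which is absurd for large $L$. Hence $\lambda>0$ for every class, and all mean indices are positive.

\smallskip\noindent\emph{Constancy.}
Let $j$ have the parity of $X$ and satisfy $\lambda s+C_1<j<\lambda t-C_1$. Add up the coefficients of $\zeta^i$ with $i<j$ on both sides of \eqref{eq:class}. On the left we get $-N$, since all exponents of $Q^s$ are less than $j$ and all exponents of $Q^t$ are greater. On the right the sum telescopes to $-c'_j$. By \eqref{eq:range}, every iterate of index $j$ of an orbit in $X$ has action in $(s,t)$. So $c_j(X)=c'_j=N$.

Thus $c_j(X)$, for $j$ of the parity of $X$, is constant on intervals of length $\lambda L-2C_1$ arbitrarily far to the right. As $L$ is arbitrary, Corollary \ref{cor:const} gives $c_j(X)=2\sigma(X)$ for all $j>n$ of that parity.

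\smallskip
Summing over the classes, we find that for $j>n$ the number $c_j$ equals $2\sigma_+$ if $j\equiv n$ and $2\sigma_-$ otherwise. Put $D=2\sigma_-$. Proposition \ref{prop:res} with $r_B=c_B=n+1$ gives $2\sigma_+=D+1$. \qed

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:gap}}

Suppose that $\alpha$ has $r\leq n$ simple closed orbits. Then Theorem \ref{thm:rigid} applies with $D=2\sigma_-$, and Proposition \ref{prop:res} gives
\begin{equation}
\label{eq:final}
a_+\geq n+1-D+a_-.
\end{equation}

Assume first that $r_-\leq1$. If $r_-=0$, then $D=0$. If $r_-=1$, then Lemma \ref{lem:single} applies to the only orbit in $\PP_-$ and gives $D=1$. In both cases $D=r_-$, and \eqref{eq:final} yields $r\geq a_++r_-\geq n+1$. This is a contradiction, so $r_-\geq2$. In particular $D>0$.

Next, $\PP_+$ is not empty, since $2\sigma_+=D+1$. If it consisted of one orbit, Lemma \ref{lem:single} would give $D+1=1$, contradicting $D>0$. So $r_+\geq2$ as well. This proves the second assertion of Theorem \ref{thm:main}. In particular, $r\leq n$ forces $r\geq4$, which is the first assertion.

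Finally, still assuming that $r\leq n$, let $j\not\equiv n$. Apply Lemma \ref{lem:rec} to $X=\PP_-$, with $d$ large. By Theorem \ref{thm:rigid},
\[
D=c_{d+j}\leq c_j+c_{-j}+a_-.
\]
Combining this with \eqref{eq:final} and $r_-\geq2$, we obtain
\[
c_j+c_{-j}\geq n+1-a_+\geq n+1-r+r_-\geq3.
\]
This proves Theorem \ref{thm:gap}. \qed

\end{document}
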